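\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\End}{\mathrm{End}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\title[Dynamical Manin--Mumford via degenerations]{The dynamical Manin--Mumford problem via degenerations of endomorphisms}
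\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For all $N,d\ge2$ we construct a $p$-adically open set of degree $d$ endomorphisms of $\bbP^N$ for which every proper subvariety contains only finitely many preperiodic points. The set contains a positive proportion of the endomorphisms defined over $\bbQ$. These maps satisfy the dynamical Manin--Mumford conjecture, and their only periodic subvarieties are points and $\bbP^N$. The same conclusions were known for maps with algebraically independent coefficients. Our maps are close to a degeneration with holes along a flag. The asymptotics of the derivative near the holes confine the preperiodic points of a subvariety to a very thin set, and a determinant estimate finishes the proof.
\end{abstract}

\maketitle

\section{Introduction}

For $N\ge1$ and $d\ge2$, let $\End_d^N$ be the variety of endomorphisms
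\[
f=[F_0:\ldots:F_N]\colon\bbP^N\to\bbP^N
\]
given by forms of degree $d$ without a common zero. A point or an irreducible subvariety of $\bbP^N$ is \emph{preperiodic} if it has finitely many forward images. The preperiodic points of $f$ are algebraic over the field generated by its coefficients, and they are Zariski dense in every preperiodic subvariety \cite[Theorem~5.1]{Fak03}.

The dynamical Manin--Mumford conjecture of S.-W.~Zhang \cite{Zhang} asks for the converse: in characteristic zero, a subvariety with a Zariski dense set of preperiodic points should be preperiodic. Counterexamples coming from complex multiplication led to a corrected statement \cite{GTZ}, which is open in general. The cases known over number fields rely on additional structure. Besides the classical case of algebraic groups, they include coordinatewise maps of $(\bbP^1)^n$ \cite{GNY} and regular polynomial maps of the plane under a condition at infinity \cite{DFR}. Xie \cite{Xie} proved the statement for \emph{periodic} points of lifts of Frobenius, which form a $p$-adically open set when $d$ is a power of $p$. For sparsity and uniformity results in families, see \cite{GTV,GT}.

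A typical endomorphism is expected to satisfy much more: no proper subvariety should contain infinitely many preperiodic points. This leaves a basic question. Is there a map with this property defined over a number field? We show that there are many, in every dimension and every degree.

\begin{theorem}\label{main}
Let $N,d\ge2$ and let $p$ be a prime. There is a nonempty open subset $\mathcal V\subset\End_d^N(\bbC_p)$ such that, for every $f\in\mathcal V$, every proper subvariety of $\bbP^N$ contains only finitely many preperiodic points of $f$. If $p$ is large enough, then $\mathcal V$ contains maps defined over $\bbQ$.
\end{theorem}

The set $\mathcal V$ is explicit; see Theorem~\ref{precise}. For instance, the conclusion holds for
\begin{equation}\label{example}
f=\bigl[\,x_0^2-x_1^2-x_2^2\ :\ 7^4(x_0x_1-x_2^2)\ :\ 7^{16}(x_1^2+x_0x_2)\,\bigr].
\end{equation}
The closest earlier result is the following theorem of Fakhruddin.

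\begin{theorem}[{\cite[Theorems~1.2 and~1.3]{Fak14}}]\label{old}
Let $f\in\End_d^N(\bbC)$ have algebraically independent coefficients over $\bbQ$. Then every infinite set of preperiodic points of $f$ is Zariski dense, and the only periodic irreducible subvarieties are points and $\bbP^N$.
\end{theorem}

Its proof uses the monodromy of preperiodic points over $\End_d^N$. It discards countably many subvarieties of $\End_d^N$, among them all points defined over $\Qbar$. Theorem~\ref{main} implies Theorem~\ref{old}, since $\mathcal V$ contains maps with algebraically independent coefficients. To our knowledge, it also gives the first endomorphisms of $\bbP^N$ over $\Qbar$, $N\ge2$, with these properties. It says nothing about maps outside $\mathcal V$, and we do not obtain the Mordell--Lang statement that is also proved in \cite{Fak14}.

The starting point of the proof is an idea of Gorbovickis \cite{Gor}. He studies rational maps close to a degenerate map with holes, in the sense of DeMarco \cite{DeM}. The cycles created near the holes have multipliers that blow up at explicit rates, and comparing these rates yields transversality in parameter space. A related degeneration of maps of $\bbP^1$ appears in \cite{GRZ}. We use a degeneration of $\bbP^N$ in which \emph{every} cycle is created near holes, and in which different directions are expanded at different explicit rates. Comparing the rates now yields transversality in dynamical space: the Cantor sets that carry the cycles cannot follow any smooth analytic hypersurface.

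Two other tools are borrowed. The Cantor sets are built by the usual graph transform; for non-archimedean horseshoes see \cite{ADP}. The last step is a $p$-adic form of the determinant method of Bombieri--Pila and Heath-Brown \cite{BP,HB}. Determinants of forms built from iterates have been used in arithmetic dynamics by Looper \cite{Looper}.

Over $\bbQ$, the theorem has the following consequence.

\begin{corollary}\label{cor}
Let $N,d\ge2$, and order $\End_d^N(\bbQ)$ by the height of the coefficients. The maps $f$ with the following three properties form a set of positive lower density:
\begin{enumerate}[(a)]
\item every proper subvariety of $\bbP^N_\bbC$ contains only finitely many preperiodic points;
\item the only preperiodic irreducible subvarieties of $\bbP^N_\bbC$ are points and $\bbP^N_\bbC$;
\item every point of $\bbP^N(\bbC)$ is preperiodic or has a Zariski dense orbit.
\end{enumerate}
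\end{corollary}

\begin{proof}
Take $p$ large. The set $\mathcal V$ contains all maps whose primitive integer coefficient vector lies in a suitable residue class modulo a power of $p$, and these maps have positive density. Their preperiodic points are defined over $\Qbar$, so Theorem~\ref{main} gives (a). A periodic subvariety of positive dimension contains infinitely many periodic points by \cite[Theorem~5.1]{Fak03}. Since $f$ preserves the dimension of subvarieties, (b) follows. The closure of an infinite orbit has a preperiodic component of positive dimension, which gives (c).
\end{proof}

\section{Strategy of the proof of Theorem~\ref{main}}

\subsection{A degeneration with holes along a flag}

Fix $N,d\ge2$ and put
\[
a_0=0,\qquad a_i=(2N)^i\quad(1\le i\le N).
\]
Given an endomorphism $G=[G_0:\ldots:G_N]$ of degree $d$, we consider the family
\begin{equation}\label{family}
F=(G_0,\ t^{a_1}G_1,\ \ldots,\ t^{a_N}G_N),\qquad f=[F],
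\end{equation}
which degenerates as $t\to0$. For $0\le u\le N$, the \emph{holes of index $u$} are the points of
\[
H_u=\{x\in\bbP^N:\ x_{u+1}=\ldots=x_N=0,\ \ G_0(x)=\ldots=G_{u-1}(x)=0\}.
\]
Near them we use the chart $x_u=1$, with coordinates and functions
\[
y=(x_0,\ldots,x_{u-1}),\qquad z=(x_{u+1},\ldots,x_N),\qquad g_i=G_i/G_u .
\]
We identify a hole with its $y$-coordinate. For $h\in H_u$ put
\[
A_h=\Bigl(\frac{\partial g_i}{\partial x_j}(h)\Bigr)_{0\le i,j<u}.
\]
Let $R_j(h)$ be the span of the first $j$ rows of $A_h$, and let $L_j$ be the space of row vectors of length $u$ whose first $j$ entries vanish.

\begin{definition}\label{admissible}
A tuple $G$ of forms over an algebraically closed field is \emph{admissible} if it has no common zero and the following conditions hold for every $u\in\{0,\ldots,N\}$:
\begin{enumerate}[(1)]
\item $H_u$ consists of $d^u$ points, and $x_uG_u$ vanishes at none of them;
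\item for distinct $h,h'\in H_u$ and $0\le j<u$, we have $L_j\cap R_j(h)=0$, and no nonzero element of $L_j\cap R_{j+1}(h)$ annihilates $h'-h$;
\item if $u<N$ and $h\in H_u$, then $G^{-1}(G(h))$ consists of $d^N$ points, and $h$ is the only one of them with $x_N=0$.
\end{enumerate}
\end{definition}

By B\'ezout's theorem, (1) implies that $A_h$ is invertible, and (3) implies that $G$ is unramified over $G(h)$.

\begin{lemma}\label{generic}
Over any algebraically closed field, a general tuple $G$ is admissible. For every sufficiently large prime $p$ there is an admissible tuple with coefficients in $\mathbb F_p$.
\end{lemma}

\begin{proof}
Condition (1) holds because $u$ general forms on $\bbP^u$ meet transversally, away from any given hypersurface.

For (2), consider the triples $(G,h,h')$, where $h\ne h'$ are points of the $y$-space at which $G_0,\ldots,G_{u-1}$ vanish. They form a vector bundle over the space of pairs $(h,h')$. Its total space is irreducible and has the same dimension as the space of tuples $G$. Condition (2) asks that certain determinants do not vanish. It holds for
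\[
h=0,\quad h'=(1,\ldots,1),\quad G_i=x_i(x_u-x_i)x_u^{d-2}\ \ (i<u),\quad G_u=x_u^d,
\]
where $A_h$ is the identity. So the triples violating it lie in a subvariety of smaller dimension, which does not dominate the space of tuples.

For (3), argue in the same way with pairs $(G,h)$. The condition is open. It holds when $G_u$ is general and each $G_i$, $i\ne u$, is a product of $d$ linear forms which are general subject to the first of them vanishing at $h$.

Finally, by Chevalley's theorem the admissible tuples form a constructible set over $\bbZ$. Hence a tuple with integer coefficients that is admissible over $\Qbar$ stays admissible modulo all but finitely many primes.
\end{proof}

\begin{example}
The tuple $G=(x_0^2-x_1^2-x_2^2,\ x_0x_1-x_2^2,\ x_1^2+x_0x_2)$ is admissible in every characteristic $p\ge7$. Indeed,
\[
H_0=\{[1:0:0]\},\qquad H_1=\{[\pm1:1:0]\},\qquad H_2=\{[1/s:s:1]:\ s^4+s^2-1=0\},
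\]
and $G_2=s^2+1/s\neq0$ on $H_2$. The fiber of $G$ through $H_0$ is $\{[1:s^2:s]:s^4+s=0\}$. Parametrize the conic $G_0=0$ by $[1+s^2:1-s^2:2s]$. The fibers through the points of $H_1$ are then given by $s\in\{0,-1,\pm\sqrt{-1}\}$ and by $s\in\{\infty,1,1\pm\sqrt2\}$. Condition (2) holds for $u=2$ because this conic is smooth, $\partial G_0/\partial x_0\ne0$ on $H_2$, and the points of $H_2$ have distinct coordinates $x_1$.
\end{example}

Let $\cO$ be the valuation ring of $\bbC_p$. Theorem~\ref{main} and the claim about \eqref{example} follow from the next statement.

\begin{theorem}\label{precise}
Let $t\in\bbC_p$ with $0<|t|<1$, and let $G$ have coefficients in $\cO$ and admissible reduction. Then every proper subvariety of $\bbP^N$ contains only finitely many preperiodic points of the map $f$ in \eqref{family}.
\end{theorem}

The proof compares two ways of measuring the preperiodic points of a subvariety. We use maximum norms, and the chordal metric $\dist$ on $\bbP^N(\bbC_p)$. For a point $x$ with homogeneous coordinates $X$, put
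\[
\Theta_n(x)=\|F^n(X)\|\big/\|X\|^{d^n}.
\]

\begin{definition}\label{thin}
A closed ball $B(x,r)$, where $r<|t|$ is a power of $|t|$, has \emph{level $n$} if $\Theta_n$ is constant on $B(x,r/|t|)$. A set is \emph{$m$-thin} if, for every $\varepsilon>0$, it is covered by finitely many balls of levels $n_i$ with $\sum_i d^{-mn_i}<\varepsilon$.
\end{definition}

The first proposition is local and contains all the information coming from the degeneration.

\begin{proposition}\label{prop_local}
Under the hypotheses of Theorem~\ref{precise}, the following holds.
\begin{enumerate}[(i)]
\item For all $a\ge0$ and $b\ge1$, the finite scheme $\{f^{a+b}(x)=f^a(x)\}$ is reduced.
\item If $Z\subset\bbP^N$ is an irreducible subvariety of dimension $m$, $1\le m<N$, then the set of preperiodic points in $Z(\bbC_p)$ is $m$-thin.
\end{enumerate}
\end{proposition}

The second proposition is global.

\begin{proposition}\label{prop_global}
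Suppose that $F$ has coefficients in $\Qbar\cap\cO$. Let $Z\subset\bbP^N$ be an irreducible subvariety of dimension $m\ge1$ defined over $\Qbar$. If the set of preperiodic points in $Z(\bbC_p)$ is $m$-thin, then it is not Zariski dense in $Z$.
\end{proposition}

The two propositions are proved in Sections~\ref{sec:holes} and~\ref{sec:det}.

\subsection{Proof of the main theorem modulo Propositions~\ref{prop_local} and~\ref{prop_global}}

\begin{proof}[Proof of Theorem~\ref{precise}]
Suppose that a nonzero form $P$ vanishes at infinitely many preperiodic points of $f$.

We first reduce to the case of algebraic coefficients. Let $\mathcal R\subset\bbC_p$ be the $\Qbar$-algebra generated by $t$, the coefficients of $G$ and $P$, and the inverse of the resultant of $F$. The inclusion $\mathcal R\subset\bbC_p$ is a smooth $\bbC_p$-point of the variety $\operatorname{Spec}\mathcal R$, so it is a limit of $\Qbar$-points. At a nearby $\Qbar$-point we obtain $t'$, $G'$, $f'$ and $P'\ne0$, where $|t'|=|t|$ and $G'$ has the same reduction as $G$.

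The scheme $\{f^{a+b}(x)=f^a(x),\ P(x)=0\}$ is finite over $\mathcal R$. Its fiber at the chosen point is reduced by Proposition~\ref{prop_local}(i), and by semicontinuity its length is at least that of the generic fiber. Hence $P'$ vanishes at infinitely many preperiodic points of $f'$.

The Zariski closure of these points has an irreducible component $Z$ of dimension $m$ with $1\le m<N$. It is defined over $\Qbar$, and preperiodic points are dense in it. This contradicts Propositions~\ref{prop_local}(ii) and~\ref{prop_global}, applied to $f'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\mathcal V$ be the set of maps \eqref{family} with $t=p$ and with $G$ as in Theorem~\ref{precise}. The condition on $G$ depends only on its reduction, so $\mathcal V$ is open. By Lemma~\ref{generic} it is nonempty, and for large $p$ it contains maps with integer coefficients.
\end{proof}

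\section{Local asymptotics near the holes}\label{sec:holes}

In this section we prove Proposition~\ref{prop_local}. From now on $H_u$, $A_h$, $R_j(h)$ and $L_j$ refer to the reduction of $G$. For $h\in H_u$, let $U_h\subset\bbP^N(\bbC_p)$ be the set of points that reduce to $h$.

We write $\bbD^u=\cO^u$, and $\cO\langle y\rangle$ for the ring of power series over $\cO$ converging on $\bbD^u$. The supremum norm of such a series is the largest absolute value of its coefficients. We use two standard facts about a map given by power series over $\cO$ on an open unit ball. It is $1$-Lipschitz, and it differs from its tangent map at any point by at most the square of the distance to that point. If its linear part is invertible over $\cO$, then it is an isometry onto an open unit ball, and its inverse is again given by power series over $\cO$.

Let $1\le u\le N$. In the chart $x_u=1$ we have
\begin{equation}\label{chart}
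f(y,z)=\bigl(E^{-1}g'(y,z),\ Sg''(y,z)\bigr),
\end{equation}
where $g'=(g_i)_{i<u}$, $g''=(g_i)_{i>u}$, and
\[
E=\diag(t^{a_u-a_i})_{i<u},\qquad S=\diag(t^{a_i-a_u})_{i>u}.
\]
On each $U_h$, the functions $g_i$ are power series over $\cO$. When $u=N$, the objects $z$, $g''$ and $S$ are absent. Put
\[
\mu=|t|^{a_u},\qquad \rho=\mu^{1-1/(2N)},\qquad \sigma=\mu^{2N-1}.
\]
The choice of the exponents $a_i$ gives
\begin{equation}\label{rates}
\|E\|\le\rho,\qquad \|E^{-1}\|=\mu^{-1},\qquad \|S\|\le\sigma,\qquad \rho^2<\mu .
\end{equation}
Let $\tau$ be the left shift on $H_u^\bbZ$. The \emph{past} of a sequence $\omega\in H_u^\bbZ$ is $(\omega_k)_{k<0}$, and its \emph{future} is $(\omega_k)_{k\ge0}$.

\begin{lemma}[Orbits near the holes]\label{orbits}
To every $\omega\in H_u^\bbZ$ one can attach a series $\gamma_\omega\in\cO\langle y\rangle^{N-u}$ depending only on the past, a map $\varphi_\omega\colon\bbD^u\to\bbD^u$ depending only on $(\omega_k)_{k\le0}$, and a point
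\[
x(\omega)=\bigl(y(\omega),\gamma_\omega(y(\omega))\bigr)\in U_{\omega_0},
\]
with the following properties.
\begin{enumerate}[(i)]
\item We have $\varphi_\omega(y)=\psi_\omega(Ey)$, where $\psi_\omega$ is given by power series over $\cO$ on the open unit ball, and its derivative at every point reduces to $A_{\omega_0}^{-1}$.
\item For $y\in\bbD^u$, the point $(\varphi_\omega(y),\gamma_\omega(\varphi_\omega(y)))$ lies in $U_{\omega_0}$, and $f$ sends it to $(y,\gamma_{\tau\omega}(y))$. Moreover $y(\omega)=\varphi_\omega(y(\tau\omega))$, so that $f(x(\omega))=x(\tau\omega)$.
\item If $\omega_k=\omega'_k$ for $-n'\le k<n$, where $n,n'\geq0$, then
\[
\|\gamma_\omega-\gamma_{\omega'}\|\le\sigma^{n'},\qquad \|x(\omega)-x(\omega')\|\le\max(\rho^n,\sigma^{n'}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma$ be the set of $\gamma\in\cO\langle y\rangle^{N-u}$ with $\|\gamma\|\le\sigma$. For $h\in H_u$ and $\gamma\in\Gamma$, consider the map $y\mapsto g'(y,\gamma(y))$ on the open unit ball of points reducing to $h$. Its values reduce to $0$, and its derivative reduces to $A_h$. It is therefore an isometry onto the open unit ball about $0$. Call its inverse $\psi_{h,\gamma}$, and set
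\[
\varphi_{h,\gamma}(y)=\psi_{h,\gamma}(Ey),\qquad
T_h\gamma=S\,g''(\varphi_{h,\gamma},\,\gamma\circ\varphi_{h,\gamma})\in\Gamma .
\]
By \eqref{chart}, the map $f$ sends $(\varphi_{h,\gamma}(y),\gamma(\varphi_{h,\gamma}(y)))$ to $(y,T_h\gamma(y))$. The inverses of two isometries are as close as the isometries themselves, so
\[
\|\varphi_{h,\gamma}-\varphi_{h,\tilde\gamma}\|\le\|\gamma-\tilde\gamma\|,\qquad
\|T_h\gamma-T_h\tilde\gamma\|\le\sigma\|\gamma-\tilde\gamma\| .
\]
Each $\varphi_{h,\gamma}$ is $\rho$-Lipschitz. We may thus define
\[
\gamma_\omega=\lim_{n\to\infty}T_{\omega_{-1}}\cdots T_{\omega_{-n}}(0),\qquad
\varphi_\omega=\varphi_{\omega_0,\gamma_\omega},\qquad
y(\omega)=\lim_{n\to\infty}\varphi_\omega\circ\cdots\circ\varphi_{\tau^n\omega}(0).
\]
Parts (i) and (ii), and the first bound in (iii), follow. In the situation of (iii), the maps $\varphi_{\tau^k\omega}$ and $\varphi_{\tau^k\omega'}$ differ by at most $\sigma^{n'}$ for $0\le k<n$. This gives the second bound.
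\end{proof}

Put $\Lambda_u=\{x(\omega):\omega\in H_u^\bbZ\}$, a compact set with $f(\Lambda_u)=\Lambda_u$. For $u=0$ there is a single hole $h$, and $f$ is a strict contraction of $U_h$ into a smaller closed ball. We let $\Lambda_0$ consist of its fixed point. Finally, set
\[
\Omega=\bigcup_{u=0}^N\ \bigcup_{q\ge0}f^{-q}(\Lambda_u).
\]

\begin{lemma}[Location of the preperiodic points]\label{location}
The set $\Omega$ is compact and contains all preperiodic points. The map $f$ is unramified at every point of $\Omega$, and all fixed points of its iterates are simple.
\end{lemma}

\begin{proof}
Counted with multiplicity, $f^n$ has $1+d^n+\ldots+d^{nN}$ fixed points. The sequences fixed by $\tau^n$ give $d^{nu}$ distinct fixed points in $\Lambda_u$, and the sets $\Lambda_u$ are disjoint by condition (1). Hence there are no other fixed points, and all of these are simple. In particular $\Omega$ contains every preperiodic point.

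For $u=N$, the map $\varphi_\omega$ depends only on $h=\omega_0$, and we call it $\varphi_h$. A point $y$ of the polydisc $\bbD^N$ in the chart $x_N=1$ has the $d^N$ distinct preimages $\varphi_h(y)\in\bbD^N$. So these are all its preimages, and $f$ is unramified at them. Thus $f^{-1}(\Lambda_N)=\Lambda_N$.

Now let $u<N$ and $x\in\Lambda_u$. Write $x=f(x^-)$ with $x^-\in\Lambda_u\cap U_h$. Since $f$ is $G$ followed by a linear automorphism, $f^{-1}(x)=G^{-1}(G(x^-))$. By condition (3) and Hensel's lemma, this fiber consists of $x^-$ and $d^N-1$ further points. These points lie in $\bbD^N$ and depend continuously on $x^-$. Hence $f$ is unramified over $\Lambda_u$, and
\[
f^{-1}(\Lambda_0\cup\ldots\cup\Lambda_{N-1})=\Lambda_0\cup\ldots\cup\Lambda_{N-1}\cup\Lambda'
\]
for a compact set $\Lambda'\subset\bbD^N$.

It follows that $\Omega$ is the union of the sets $\Lambda_u$ and the sets $f^{-q}(\Lambda')$, $q\ge0$. The latter are finite unions of images of $\Lambda'$ under compositions of $q$ maps $\varphi_h$. They are therefore compact, and they lie within distance $\rho^q$ of $\Lambda_N$, where $\rho$ is taken for $u=N$. So $\Omega$ is compact, and $f$ is unramified on it.
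\end{proof}

We now fix $u\ge1$ again and study how a subvariety meets $\Lambda_u$. The graph $W_\omega$ of $\gamma_\omega$ over $\bbD^u$ is called a \emph{leaf}.

\begin{lemma}[Leaves are transcendental]\label{leaves}
A proper subvariety of dimension at most $u$ contains no leaf.
\end{lemma}

\begin{proof}
This is clear for $u=N$, so let $u<N$. By condition (3), the map $G$, and hence $f$, is injective on $\bigcup_{h\in H_u}U_h$. By Lemma~\ref{orbits}(ii), every point of $W_\omega$ has a backward orbit that visits $U_{\omega_{-1}},U_{\omega_{-2}},\ldots$ in turn. Therefore leaves with different pasts are disjoint.

Let $Y_\omega$ be the Zariski closure of $W_\omega$. The part of $W_\omega$ lying over the open set $\varphi_\omega(\bbD^u)$ is Zariski dense in $Y_\omega$, by the identity theorem. Its image is $W_{\tau\omega}$, so $f(Y_\omega)=Y_{\tau\omega}$. Thus $Y_\omega=f^n(Y_{\tau^{-n}\omega})$ does not depend on $\omega_{-1},\ldots,\omega_{-n}$. Since $n$ is arbitrary, $Y_\omega$ contains infinitely many disjoint graphs over $\bbD^u$. Hence $\dim Y_\omega>u$.
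\end{proof}

The next lemma is the transversality statement. It uses the fact that the diagonal entries of $E$ have distinct absolute values, all of which exceed $\|E\|^2$.

\begin{lemma}[Transversality along a leaf]\label{transversal}
Let $\omega\in H_u^\bbZ$, and let $Q\in\cO\langle y\rangle$ satisfy $Q(y(\omega))=0$ and $dQ(y(\omega))\ne0$. Then there is an integer $n_0\geq0$ with the following property. If $n\ge n_0$, and $\omega'$ satisfies $\omega'_k=\omega_k$ for all $k<n$ and $\omega'_n\ne\omega_n$, then
\[
|Q(y(\omega'))|\ge\mu^{n+n_0}.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{orbits}(i), the derivative of $\varphi_{\tau^k\omega}$ at $y(\tau^{k+1}\omega)$ is $P_kE$, where $P_k\in\mathrm{GL}_u(\cO)$ reduces to $A_{\omega_k}^{-1}$. Define row vectors by
\[
\ell_0=dQ(y(\omega)),\qquad \ell_{k+1}=\ell_kP_kE .
\]
Then $\|\ell_{k+1}\|\ge\mu\|\ell_k\|$. Let $\bar\ell_k$ be the reduction of a multiple of $\ell_k$ of norm $1$.

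We first determine the direction of $\bar\ell_k$ for large $k$. We claim that, for $0\le j\le u$,
\begin{equation}\label{cone}
\bar\ell_k\notin R_j(\omega_k)\quad\Longrightarrow\quad\bar\ell_{k+1}\in L_j .
\end{equation}
Indeed, the hypothesis says that some entry of $\ell_kP_k$ with index $i\ge j$ has absolute value $\|\ell_k\|$. The factors $|t|^{a_u-a_i}$ increase strictly with $i$. So after multiplication by $E$, this entry is strictly larger than all entries with index less than $j$. This proves \eqref{cone}.

Since $L_j\cap R_j(\omega_k)=0$, it follows that $\bar\ell_k\in L_j$ implies $\bar\ell_{k+1}\in L_j$. Let $j<u$ be the largest index such that $\bar\ell_k\in L_j$ for some $k$. No $\bar\ell_{k+1}$ lies in $L_{j+1}$, so \eqref{cone} shows that $\bar\ell_k\in R_{j+1}(\omega_k)$ for every $k$. Hence $\bar\ell_n\in L_j\cap R_{j+1}(\omega_n)$ for all large $n$.

Take such an $n$, and take $\omega'$ as in the statement. Put $\Delta_k=y(\tau^k\omega')-y(\tau^k\omega)$. The vector $\Delta_n$ reduces to $\omega'_n-\omega_n$, so condition (2) gives
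\[
|\ell_n\Delta_n|=\|\ell_n\| .
\]
For $0\le k<n$ we have $\varphi_{\tau^k\omega'}=\varphi_{\tau^k\omega}$. Therefore $\|\Delta_k\|\le\rho^{n-k}$ and
\[
\Delta_k=P_kE\Delta_{k+1}+\delta_k,\qquad \|\delta_k\|\le\|E\Delta_{k+1}\|^2\le\rho^{2(n-k)} .
\]
Consequently
\[
\ell_0\Delta_0=\ell_n\Delta_n+\sum_{k<n}\ell_k\delta_k,\qquad
|\ell_k\delta_k|\le\|\ell_n\|\,(\rho^2/\mu)^{n-k}<\|\ell_n\| ,
\]
by \eqref{rates}. Thus $|\ell_0\Delta_0|=\|\ell_n\|\ge\mu^n\|\ell_0\|$.

Finally, $|Q(y(\omega'))-\ell_0\Delta_0|\le\rho^{2n}$, which is less than $\mu^n\|\ell_0\|$ for large $n$. So $|Q(y(\omega'))|\ge\mu^n\|\ell_0\|$ for all large $n$, as required.
\end{proof}

Define $\alpha_u>0$ by $\mu^{\alpha_u}=1/d$, and write $\dim_H$ for Hausdorff dimension.

\begin{lemma}[Intersections with subvarieties]\label{slices}
If $Z$ is an irreducible subvariety of dimension $m$, $1\le m<N$, then $\dim_H(Z\cap\Lambda_u)<m\alpha_u$.
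\end{lemma}

\begin{proof}
Suppose first that $u<m$. Given $T>0$, put
\[
n=\Bigl\lceil\frac{2NT}{2N-1}\Bigr\rceil,\qquad n'=\Bigl\lceil\frac{T}{2N-1}\Bigr\rceil .
\]
By Lemma~\ref{orbits}(iii), the set $\Lambda_u$ is covered by $d^{u(n+n')}$ balls of radius $\mu^T$. Hence
\[
\dim_H\Lambda_u\le\frac{2N+1}{2N-1}\,u\alpha_u<(u+1)\alpha_u\le m\alpha_u .
\]

Now suppose that $u\ge m$. Choose finitely many polynomials $P$ over $\cO$ that define $Z$ in our chart. For one of them and a multi-index $\beta$, put
\[
Q_\omega=\partial_y^\beta\bigl(P(y,\gamma_\omega(y))\bigr)\in\cO\langle y\rangle .
\]
Let $x(\omega)\in Z$. By Lemma~\ref{leaves}, some series $P(y,\gamma_\omega(y))$ is nonzero, so it vanishes at $y(\omega)$ to a finite positive order. As the characteristic is zero, there is $\beta$ with $Q_\omega(y(\omega))=0$ and $dQ_\omega(y(\omega))\ne0$. Lemma~\ref{transversal} then provides an integer $n_0$.

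The sequences $\omega$ with $x(\omega)\in Z$ fall into countably many classes according to the data $P$, $\beta$, $n_0$ and $\omega_0,\ldots,\omega_{n_0-1}$. It suffices to bound the dimension of the image of each class by a fixed number less than $\alpha_u$.

Let $\omega$ and $\tilde\omega$ belong to one class, and suppose that $\omega_k=\tilde\omega_k$ for $-n'\le k<0$. Let $\omega'$ have the past of $\omega$ and the future of $\tilde\omega$. By Lemma~\ref{orbits}(iii),
\[
\|Q_\omega-Q_{\tilde\omega}\|\le\sigma^{n'},\qquad \|y(\omega')-y(\tilde\omega)\|\le\sigma^{n'} .
\]
Since $Q_{\tilde\omega}(y(\tilde\omega))=0$, we get $|Q_\omega(y(\omega'))|\le\sigma^{n'}$. If the futures of $\omega$ and $\tilde\omega$ first differ at time $n$, then $n\ge n_0$, and Lemma~\ref{transversal} gives $\mu^{n+n_0}\le\sigma^{n'}$. That is,
\[
n\ge(2N-1)n'-n_0 .
\]
Whether or not the futures differ, Lemma~\ref{orbits}(iii) now yields
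\[
\|x(\omega)-x(\tilde\omega)\|\le\rho^{(2N-1)n'-n_0}.
\]
So the image of the class is covered by $d^{un'}$ balls of this radius, for every $n'$. Its dimension is at most
\[
\frac{2Nu}{(2N-1)^2}\,\alpha_u\le\frac{2N^2}{(2N-1)^2}\,\alpha_u<\alpha_u,
\]
where the last inequality holds because $N\ge2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_local}]
The scheme in (i) is the preimage under $f^a$ of the scheme of fixed points of $f^b$. It is reduced by Lemma~\ref{location}.

For (ii), we first estimate the levels of balls. If $\|X\|=1$, then $|t|^{a_N}\le\|F(X)\|\le1$. It follows that $f$ is Lipschitz on $\bbP^N(\bbC_p)$, and that $\Theta_1$ is constant on every open ball of radius $|t|^{a_N}$. We also have
\[
\Theta_n=\prod_{k=0}^{n-1}(\Theta_1\circ f^k)^{d^{n-1-k}} .
\]
So $\Theta_n(x')=\Theta_n(x)$ whenever $\dist(f^k(x'),f^k(x))<|t|^{a_N}$ for all $k<n$. In particular, every point is the center of balls of every level.

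Let $u\ge1$. By \eqref{chart}, the map $f$ multiplies distances less than $\mu$ from a point of $\Lambda_u$ by at most $\mu^{-1}$. Hence for every $q$ there is a power $c_q$ of $|t|$ such that
\begin{equation}\label{levels}
B(x,c_q\mu^n)\ \text{ has level } n\quad\text{for all }x\in f^{-q}(\Lambda_u)\text{ and all } n\ge0 .
\end{equation}

By Lemma~\ref{location}, the map $f^q$ is locally bi-Lipschitz on the compact set $f^{-q}(\Lambda_u)$. It sends $Z\cap f^{-q}(\Lambda_u)$ into $f^q(Z)\cap\Lambda_u$, and $f^q(Z)$ is irreducible of dimension $m$. Lemma~\ref{slices} therefore gives
\[
\dim_H\bigl(Z\cap f^{-q}(\Lambda_u)\bigr)<m\alpha_u .
\]
Since $(\mu^n)^{m\alpha_u}=d^{-mn}$, this set can be covered by countably many balls \eqref{levels} with $\sum d^{-mn_i}$ as small as we wish. The same is true of the finite sets $f^{-q}(\Lambda_0)$.

Taking the union over $u$ and $q$, we cover $Z\cap\Omega$ by countably many balls with $\sum d^{-mn_i}<\varepsilon$. The balls are open and $Z\cap\Omega$ is compact, so finitely many of them suffice. By Lemma~\ref{location}, they cover all preperiodic points of $Z$.
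\end{proof}

\section{A determinant estimate for thin sets}\label{sec:det}

It remains to prove Proposition~\ref{prop_global}. We evaluate forms built from an iterate of $F$ at many preperiodic points of $Z$. The resulting determinant is of moderate size at every place. Thinness makes it so small at one place that the product formula fails.

Let $K\subset\bbC_p$ be a number field over which $F$ and $Z$ are defined, and let $v$ be the induced place. For a place $w$ of $K$, let $n_w$ be its local degree and $\bbC_w$ the completion of an algebraic closure of $K_w$. We identify $\bbC_v$ with $\bbC_p$.

\begin{lemma}[Bounded lifts]\label{lifts}
Every preperiodic point has homogeneous coordinates $X\in\Qbar^{N+1}$ with finite $F$-orbit. There are constants $c_w\ge0$, almost all zero, such that every vector of $\bbC_w^{N+1}$ with finite $F$-orbit has norm at most $e^{c_w}$.
\end{lemma}

\begin{proof}
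If $F^{a+b}(X)=cF^a(X)$, multiply $X$ by a $(d^{a+b}-d^a)$-th root of $1/c$. By the Nullstellensatz, there are constants $c_w\ge0$, almost all zero, with $\|F(X)\|_w\ge e^{-(d-1)c_w}\|X\|_w^d$. A vector of norm greater than $e^{c_w}$ then has an unbounded orbit.
\end{proof}

Let $\mathcal H$ be the Hilbert function of $Z$, and fix $C$ with $\mathcal H(\nu)\le C\nu^m$ for all $\nu\ge1$. For integers $j,k\ge1$, a \emph{$(j,k)$-form} is a product $M(X)\,M'(F^j(X))$, where $M$ and $M'$ are monomials of degree $k$.

\begin{lemma}[Many points in one ball]\label{minor}
Let $B$ be a ball of level $n\le j$. Let $X_1,\ldots,X_q\in\bbC_p^{N+1}$ be vectors with finite $F$-orbits that represent points of $Z\cap B$, and let $s_1,\ldots,s_q$ be $(j,k)$-forms. If $\nu\ge1$ and $q\ge2\mathcal H(\nu)$, then
\[
\bigl|\det\bigl(s_a(X_b)\bigr)\bigr|\le\exp\bigl(2c_vkd^{\,j-n}q\bigr)\,|t|^{\nu q/2}.
\]
\end{lemma}

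\begin{proof}
Let $B=B(x,r)$. In a standard chart, parametrize $B(x,r/|t|)$ by an affine map $\zeta\mapsto X(\zeta)$, where $\zeta\in\bbD^N$ and $\|X(\zeta)\|=1$. Then $X_b=\lambda_bX(\zeta_b)$ with $\|\zeta_b\|\le|t|$. Let $\lambda$ be one of the $\lambda_b$ of largest absolute value.

The functions $\|\lambda X(\zeta)\|$ and $\|F^n(\lambda X(\zeta))\|$ are constant on $\bbD^N$, the second because $B$ has level $n$. By Lemma~\ref{lifts}, both are at most $e^{c_v}$. As $F$ has coefficients in $\cO$, we obtain $\|F^j(\lambda X(\zeta))\|\le\exp(c_vd^{\,j-n})$. So all coefficients of the polynomials $s_a(\lambda X(\zeta))$ have absolute value at most $\exp(2c_vkd^{\,j-n})$.

Replacing each $\lambda_b$ by $\lambda$ does not decrease the absolute value of the determinant. By the Cauchy--Binet formula, it is now enough to bound $\det(\zeta_b^{\beta_a})$ for multi-indices $\beta_1,\ldots,\beta_q$. If this determinant is nonzero, then the monomials $\zeta^{\beta_a}$ are linearly independent on $Z$. At most $\mathcal H(\nu)\le q/2$ of them can then have degree at most $\nu$. Hence $\sum_a|\beta_a|\ge\nu q/2$, and $|\det(\zeta_b^{\beta_a})|\le|t|^{\nu q/2}$.
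\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_global}]
Suppose that the preperiodic points are Zariski dense in $Z$. Choose a real number $M>0$ and then an integer $T\ge1$ such that
\begin{equation}\label{constants}
n_vM>4\sum_wn_wc_w,\qquad T\log(1/|t|)\ge4c_v+2M .
\end{equation}
Cover the preperiodic points of $Z(\bbC_p)$ by finitely many balls $B_i$ of levels $n_i$ with
\begin{equation}\label{cover}
\sum_id^{-mn_i}<\frac1{4\,C\,T^m\,m!}.
\end{equation}
Fix $j\ge1$ with $j\ge n_i$ for all $i$. The integer $k$ will tend to infinity.

Let $J$ be the dimension of the span of the $(j,k)$-forms restricted to $Z$. It is the value at $k$ of the Hilbert function of the graph of $f^j|_Z$ in the Segre embedding. This graph has dimension $m$ and degree $(1+d^j)^m\deg Z$. Thus $J=O(k^m)$, and for large $k$,
\begin{equation}\label{rank}
J\ge(kd^j)^m/m!\,.
\end{equation}
Choose $(j,k)$-forms $s_1,\ldots,s_J$ that are linearly independent on $Z$. By density and Lemma~\ref{lifts}, there are vectors $X_1,\ldots,X_J\in\Qbar^{N+1}$ with finite $F$-orbits, representing points of $Z$, such that
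\[
D=\det\bigl(s_a(X_b)\bigr)\ne0 .
\]

Let $\iota\colon\Qbar\to\bbC_w$ be an embedding over $K$. The vectors $\iota(X_b)$ and $F^j(\iota(X_b))$ have finite orbits, so every entry of the matrix has absolute value at most $e^{2c_wk}$. Therefore
\begin{equation}\label{trivial}
\log|\iota(D)|_w\le2c_wkJ+\epsilon_w\log J!\,,
\end{equation}
where $\epsilon_w=1$ if $w$ is archimedean and $\epsilon_w=0$ otherwise.

For $w=v$ there is a better bound. The vectors $\iota(X_b)$ represent preperiodic points of $Z(\bbC_p)$. Assign each of them to one ball $B_i$ containing the point it represents, and let $q_i$ be the number assigned to $B_i$. Put $\nu_i=Tkd^{\,j-n_i}$, and call $B_i$ \emph{crowded} if $q_i\ge2\mathcal H(\nu_i)$. By \eqref{cover} and \eqref{rank}, the number of vectors assigned to the other balls is at most
\[
\sum_i2C\nu_i^m=2C\,T^m(kd^j)^m\sum_id^{-mn_i}\le J/2 .
\]
For a crowded ball, Lemma~\ref{minor} and \eqref{constants} bound every $q_i\times q_i$ minor in the corresponding columns by $e^{-Mkq_i}$. For any other ball, such minors are at most $e^{2c_vkq_i}$. Laplace expansion along these groups of columns gives
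\begin{equation}\label{gain}
\log|\iota(D)|_v\le2c_vkJ-MkJ/2 .
\end{equation}

The bounds \eqref{trivial} and \eqref{gain} hold for all embeddings $\iota$ over $K$. The product formula for $D\neq0$ now yields
\[
0\le kJ\Bigl(2\sum_wn_wc_w-\frac{n_vM}2\Bigr)+[K:\bbQ]\log J!\,.
\]
The expression in parentheses is a negative constant by \eqref{constants}, while $\log J!=O(J\log k)$. This is a contradiction for large $k$.
\end{proof}

\begin{thebibliography}{GTV}

\bibitem[ADP]{ADP} K.~Allen, D.~DeMark and C.~Petsche, \emph{Non-Archimedean H\'enon maps, attractors, and horseshoes}, Res. Number Theory \textbf{4} (2018).

\bibitem[BP]{BP} E.~Bombieri and J.~Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. \textbf{59} (1989), 337--357.

\bibitem[DeM]{DeM} L.~DeMarco, \emph{Iteration at the boundary of the space of rational maps}, Duke Math. J. \textbf{130} (2005), 169--197.

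\bibitem[DFR]{DFR} R.~Dujardin, C.~Favre and M.~Ruggiero, \emph{On the dynamical Manin--Mumford conjecture for plane polynomial maps}, preprint, 2023.

\bibitem[Fa1]{Fak03} N.~Fakhruddin, \emph{Questions on self maps of algebraic varieties}, J. Ramanujan Math. Soc. \textbf{18} (2003), 109--122.

\bibitem[Fa2]{Fak14} N.~Fakhruddin, \emph{The algebraic dynamics of generic endomorphisms of $\bbP^n$}, Algebra Number Theory \textbf{8} (2014), 587--608.

\bibitem[GT]{GT} T.~Gauthier and J.~Taflin, \emph{Sparsity and uniformity in dynamical Manin--Mumford problems}, arXiv:2610.15169.

\bibitem[GTV]{GTV} T.~Gauthier, J.~Taflin and G.~Vigny, \emph{Sparsity of postcritically finite maps of $\bbP^k$ and beyond: a complex analytic approach}, arXiv:2305.02246.

\bibitem[GNY]{GNY} D.~Ghioca, K.~D.~Nguyen and H.~Ye, \emph{The dynamical Manin--Mumford conjecture and the dynamical Bogomolov conjecture for endomorphisms of $(\bbP^1)^n$}, Compos. Math. \textbf{154} (2018), 1441--1472.

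\bibitem[GTZ]{GTZ} D.~Ghioca, T.~J.~Tucker and S.-W.~Zhang, \emph{Towards a dynamical Manin--Mumford conjecture}, Int. Math. Res. Not. (2011), no.~22, 5109--5122.

\bibitem[Gor]{Gor} I.~Gorbovickis, \emph{Independence of multipliers via degenerations of rational maps}, arXiv:2609.06200.

\bibitem[HB]{HB} D.~R.~Heath-Brown, \emph{The density of rational points on curves and surfaces}, Ann. of Math. (2) \textbf{155} (2002), 553--598.

\bibitem[Loo]{Looper} N.~Looper, \emph{Arakelov--Green's functions for dynamical systems on projective varieties}, preprint, 2024.

\bibitem[Xie]{Xie} J.~Xie, \emph{Algebraic dynamics of the lifts of Frobenius}, Algebra Number Theory \textbf{12} (2018), 1715--1748.

\bibitem[ZhG]{GRZ} G.-R.~Zhang, \emph{Generic reconstruction of rational maps from multipliers of periods one and two}, arXiv:2609.07383.

\bibitem[ZhS]{Zhang} S.-W.~Zhang, \emph{Distributions in algebraic dynamics}, Surveys in Differential Geometry, vol.~X, Int. Press, 2006, 381--430.

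\end{thebibliography}

\end{document}
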